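\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\TT}{\tilde{\nabla}}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem*{TV-theorem}{Tricerri-Vanhecke Theorem}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
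\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}

\title[Pinching without a diameter bound]{A pinching theorem without diameter bound for symmetric spaces of non-compact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an irreducible symmetric space of non-compact type with rank at least two and dimension greater than six, or the Cayley hyperbolic plane. We prove that a closed Riemannian manifold whose curvature tensor is pointwise close to that of $X$ is diffeomorphic, and almost isometric, to a quotient of $X$. The pinching constant depends on $X$ alone. Hence the Gromov-Thurston examples have no analogue for these models. The proof uses the non-isometric normal flows of the cohomogeneity one foliations of $X$.
\end{abstract}

\maketitle

{\footnotesize
\textbf{Key words.} Cartan connection, cohomogeneity one foliations, curvature pinching, symmetric spaces.

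\textbf{MSC:} 53C05, 53C20, 53C24, 53C35.
}

\section{Introduction}

The work of Cartan, and later that of Ambrose and Singer~\cite{AS}, recognizes symmetric and homogeneous spaces through covariant equations for the curvature. For irreducible symmetric spaces, the curvature tensor suffices without its derivatives:

\begin{TV-theorem}\cite{TV}
A Riemannian manifold that has at every point the curvature tensor of an irreducible symmetric space $X$ is locally isometric to $X$.
\end{TV-theorem}

The pinching problem asks whether this statement is stable. We say that $(M,g)$ is \emph{$\varepsilon$-modelled on $X$} if for every $x\in M$ there is a linear isometry $u\colon T_oX\to T_xM$ such that
\[
|u^*R_x-R_X|\le\varepsilon,
\]
where $R$ is the curvature of $g$ and $R_X$ is that of $X$ at a base point $o$. If $M$ is closed and $\varepsilon$ is small, must $M$ be a quotient of $X$?

Min-Oo and Ruh studied this problem by measuring the deviation from the model with the curvature of a Cartan connection. They solved it for models of compact type~\cite{MR1}. For non-compact type there are positive answers in which $\varepsilon$ depends on an upper bound for the diameter of $M$. They are due to Gromov~\cite{G1} for real hyperbolic space and to Min-Oo and Ruh~\cite{MR2} in higher rank; see also~\cite{Ka} for homogeneous models. Gromov and Thurston~\cite{GT} showed that this dependence cannot be removed for $\R\mathrm{H}(n)$, $n\ge4$. Whether it can be removed for the other models is a natural question, and we refer to~\cite{G2} for a general discussion of such stability problems. To our knowledge, no positive answer was known for any model of non-compact type and dimension at least four.

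The closest results assume a global comparison with the model from the start. Pansu~\cite{P1} and Kleiner and Leeb~\cite{KL} proved the rigidity of the quasi-isometries of the spaces considered here. Bamler~\cite{B} proved that, in the absence of real and complex hyperbolic factors, the normalized Ricci flow recovers a locally symmetric Einstein metric of non-compact type from any uniformly small perturbation of it. In the pinching problem the comparison is only pointwise, and the locally symmetric metric has to be found.

The flows in our proof resemble one used by Carmona Jim\'enez, Castrill\'on L\'opez and D\'iaz-Ramos~\cite{CCD}. To obtain an Ambrose-Singer Theorem in cohomogeneity one, they add to a group of isometries the flow normal to its orbits. This flow preserves a canonical connection but distorts the metric. A symmetric space of non-compact type has a cohomogeneity one foliation for each direction of a maximal flat, and the corresponding normal flows commute. We use their distortion to solve the linearized problem in the supremum norm. This is the step that makes the diameter irrelevant.

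The aim of this article is to solve the pinching problem, with $\varepsilon$ depending only on $X$, for the Cayley hyperbolic plane and for all irreducible models of non-compact type and higher rank other than $\SL(3,\R)/\SO(3)$ and $\SO_0(3,2)/(\SO(3)\times\SO(2))$. This is Theorem~\ref{thm:main}. It makes no assumption on the diameter, the volume, the injectivity radius or the derivatives of the curvature.

Sec.~\ref{s:prelim} fixes the notation. In Sec.~\ref{s:infinitesimal} we show that bounded infinitesimal deformations of $X$ are trivial, and we express this fact by operators of finite range. In Sec.~\ref{s:global} these operators are transferred to $M$. They give an elliptic equation for a Cartan connection, which we solve in H\"older norms, and an $L^2$ argument then shows that the solution is flat. The algebraic input for that argument is proved in Sec.~\ref{s:decomposition}. Sec.~\ref{s:examples} discusses the hypotheses through examples and lists the models that remain open.

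\section{Preliminaries}\label{s:prelim}

Let $X=G/K$ be an irreducible symmetric space of non-compact type, where $G$ is the full isometry group. Let $\g=\fk\oplus\fp$ be the Cartan decomposition. We give $\g$ the inner product that equals the Killing form on $\fp$ and its negative on $\fk$. We scale $X$ accordingly, so that its Einstein constant is $-1/2$. The group $K$ is the stabilizer of $R_X$ in $\mathrm{O}(\fp)$. We fix an orthonormal basis $\{e_i\}$ of $\fp$.

Let $P\to M$ be a $K$-structure with a connection $\TT$. The sum of the solder form and the connection form is a \emph{Cartan connection} $\omega\colon TP\to\g$. Its curvature is
\[
\Omega=d\omega+\tfrac12[\omega,\omega]=\tilde T+(\tilde R-R_X),
\]
where $\tilde T$ and $\tilde R$ are the torsion and curvature of $\TT$. If $\Omega=0$, then $\TT$ is the Levi-Civita connection of a metric locally isometric to $X$.

We write $\cE^q$ for the $q$-forms on $M$ with values in $P\times_K\g$. We regard them as $K$-equivariant functions $P\to\Lambda^q\fp^*\otimes\g$. From now on $d$ is the exterior covariant derivative of $\omega$, and $\delta$ is its formal adjoint. Then $d^2=[\Omega,\cdot\,]$ and $d\Omega=0$. Moreover,
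\begin{equation}\label{eq:d}
d=\sum_i e^i\wedge\TT_{e_i}+\partial+\tau,\qquad \partial=\sum_ie^i\wedge\ad e_i,
\end{equation}
where $\tau$ is an operator of order zero that is linear in $\tilde T$. We put
\[
\Box=d\delta+\delta d,\qquad \mathcal A=\partial\partial^*+\partial^*\partial .
\]
For $M=X$ we take $P=G$ with its Maurer-Cartan form. In that case $P\times_K\g$ is the trivial flat bundle, and its parallel sections are the functions $h\mapsto\Ad(h^{-1})z$ with $z\in\g$.

Let $\fa\subset\fp$ be maximal abelian. Let $\g=\g_0\oplus\bigoplus_\beta\g_\beta$ be the restricted root decomposition, and let $\g=\fk\oplus\fa\oplus\fn$ be an Iwasawa decomposition. For a unit vector $\xi\in\fa$, the group with Lie algebra $(\fa\ominus\R\xi)\oplus\fn$ acts on $X\cong AN$ with cohomogeneity one and without singular orbits~\cite{BT}. Its normal flow, which is the flow added to the group in~\cite[Thm.~3.2 and Sec.~6]{CCD}, is $s\mapsto s\exp t\xi$. Right translation by $\exp t\xi$ on $G$ therefore runs the normal flows of all the translates of this foliation at once. It acts on $\g$-valued functions through the representation
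\[
(g\cdot f)(h)=\Ad(g)f(hg),\qquad x\cdot f=xf+[x,f].
\]
Here $g\in G$, and $xf$ is the derivative along the left-invariant field $x\in\g$.

\begin{lemma}\label{lem:flow}
If $\xi\in\fa$ and $\beta(\xi)\ne0$, then $\exp\xi-1$ is invertible on the space of bounded continuous $\g_\beta$-valued functions.
\end{lemma}

\begin{proof}
On this space, $\exp\xi$ is $e^{\beta(\xi)}$ times a bijective isometry for the supremum norm. The inverse is given by a geometric series.
\end{proof}

\section{Main result: infinitesimal version}\label{s:infinitesimal}

The next theorem is a linear counterpart of the rigidity results of~\cite{P1,KL}. Commuting hyperbolic flows were used to trivialize cocycles by Katok and Spatzier~\cite{KS}, and normal flows of horospheres were used in $L^p$-cohomology by Pansu~\cite{P3}.

\begin{theorem}\label{thm:bounded}
Assume that $X$ has rank at least two or is the Cayley hyperbolic plane. Let $\alpha$ be a bounded continuous $1$-form on $X$ with values in $G\times_K\g$, such that $d\alpha=0$ in the sense of distributions. Then $\alpha$ has exactly one bounded primitive.
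\end{theorem}

\begin{proof}
We work on the identity component $G_0$ of $G$. The vectors with bounded adjoint orbit form a proper ideal of the simple algebra $\g$. Thus bounded parallel sections vanish, which gives uniqueness.

Let $\cB$ be the space of finite sums of iterated left-invariant derivatives, taken as distributions, of bounded continuous functions on $G_0$. Since $X$ is simply connected, $\alpha=df$ for a section $f$ of class $C^1$. The functions $x\cdot f$, $x\in\g$, are bounded. Hence so are the functions $g\cdot f-f$, locally uniformly in $g\in G_0$.

It suffices to find $f'\in\cB\otimes\g$ such that $x\cdot f'=x\cdot f$ for all $x$. Indeed, $f-f'$ is then a parallel section, so $f'$ is a primitive of $\alpha$. Take $\varphi\in C_c^\infty(G_0)$ with integral one. Integration by parts shows that $\int\varphi(g)\,g\cdot f'\,dg$ is bounded, and this function differs from $f'$ by a bounded one.

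We are thus free to subtract elements of $\cB\otimes\g$ from $f$, and our goal is to make $c(x)=x\cdot f$ vanish. Note that
\begin{equation}\label{eq:cocycle}
c([x,y])=x\,c(y)+[x,c(y)]-y\,c(x)-[y,c(x)].
\end{equation}

Put $b(g)=g\cdot f-f$ and fix a regular $\xi_0\in\fa$. By Lemma~\ref{lem:flow}, after subtracting a bounded function from $f$ we may assume that $b(\exp\xi_0)$ takes values in $\g_0$. If $l$ commutes with $a$, then
\[
(a-1)\cdot b(l)=(l-1)\cdot b(a).
\]
We first take $a=\exp\xi_0$. Lemma~\ref{lem:flow} shows that $b(l)$ takes values in $\g_0$ for every $l\in A$. Next we take $a=\exp\xi$ for an arbitrary $\xi\in\fa$, with centralizer $\fz(\xi)\subset\g$, and $l\in\exp\fz(\xi)$. The right-hand side takes values in $\fz(\xi)$, and hence so does $b(l)$. Differentiating in $l$, we get
\begin{equation}\label{eq:centralizer}
c(\fz(\xi))\subset\cB\otimes\fz(\xi),\qquad \xi\in\fa.
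\end{equation}

\noindent\textbf{The case of rank at least two.}
For a root $\beta$, let $\fl_\beta=\bigoplus_{t\in\R}\g_{t\beta}$, and let $\fu_\beta$ be the sum of the remaining root spaces. Then $\fu_\beta\neq0$ and $[\fl_\beta,\fu_\beta]\subset\fu_\beta$. It follows that $\fu_\beta+[\fu_\beta,\fu_\beta]$ is a non-zero ideal, that is,
\begin{equation}\label{eq:generate}
\g=\fu_\beta+[\fu_\beta,\fu_\beta].
\end{equation}
In particular, no non-zero vector commutes with $\fu_\beta$.

\begin{lemma}\label{lem:derivation}
Let $\mathcal D$ be the Lie algebra of endomorphisms $D$ of $\bigoplus_{\beta\neq0}\g_\beta$ that preserve each root space and satisfy
\begin{equation}\label{eq:leibniz}
D[x,y]=[Dx,y]+[x,Dy]
\end{equation}
whenever $x$ and $y$ belong to linearly independent roots. Then $\mathcal D=\ad\g_0$.
\end{lemma}

\begin{proof}
Clearly $\ad\g_0\subset\mathcal D$. Let $D\in\mathcal D$, $x\in\g_{s\beta}$ and $y\in\g_{t\beta}$ with $s,t\neq0$. On $\fu_\beta$ we have $[D,\ad x]=\ad Dx$, and likewise for $y$. Therefore
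\[
[D,\ad[x,y]]=\ad w\quad\text{on }\fu_\beta,\qquad w=[Dx,y]+[x,Dy].
\]
If $s+t\neq0$, the left-hand side equals $\ad D[x,y]$, so~\eqref{eq:leibniz} holds for $x$ and $y$.

If $s+t=0$, then $[D,\ad[x,y]]-\ad w$ is an element of $\mathcal D$ that vanishes on $\fu_\beta$. By~\eqref{eq:generate}, each root space in $\fl_\beta$ is spanned by brackets of root vectors of $\fu_\beta$, and the two roots in such a bracket are independent. Hence this element is zero.

The spaces $[\g_\beta,\g_{-\beta}]$ span $\g_0$, and $\g_0$ acts faithfully on the sum of the root spaces. We can thus extend $D$ to $\g_0$ by $\ad Dz=[D,\ad z]$, and the identities above show that the extension is a derivation of $\g$. It is inner and commutes with $\ad\fa$, so it lies in $\ad\g_0$.
\end{proof}

Taking $\xi$ generic in $\ker\beta$ in~\eqref{eq:centralizer} gives $c(\g_\beta)\subset\cB\otimes\fl_\beta$. For $x\in\g_\beta$, let $Dx$ be the $\g_\beta$-component of $c(x)$. Let $y\in\g_\gamma$, with $\gamma$ independent of $\beta$. The terms $x\,c(y)$ and $y\,c(x)$ have no component of weight $\beta+\gamma$, so that component of~\eqref{eq:cocycle} is exactly~\eqref{eq:leibniz}. Hence $D\in\cB\otimes\mathcal D$, and $Dx=[x,f_0]$ for some $f_0\in\cB\otimes\g_0$. After subtracting $f_0$ from $f$, we have $D=0$ and still $c(\g_\beta)\subset\cB\otimes\fl_\beta$.

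For $t\neq1$, the component of weight $\beta+t\gamma$ of~\eqref{eq:cocycle} now reads $[x,c(y)_{t\gamma}]=0$. Thus $c(y)$ commutes with $\fu_\gamma$, and so $c(y)=0$. Since the root vectors generate $\g$, we conclude that $c=0$.

\smallskip
\noindent\textbf{The case of the Cayley plane.}
Here $\g=\g_{-2}\oplus\dots\oplus\g_2$ is graded by the eigenvalues of $\ad\xi$ for a suitable $\xi\in\fa$. We have $\fn=\g_1\oplus\g_2$, and the centralizer of $\fn$ is $\g_2$. We claim that
\begin{equation}\label{eq:top}
c(x)_2=0\qquad\text{for }x\in\g_i,\ i\le1.
\end{equation}
Indeed, $w=c(x)_2$ has the form $u_0+xu_1$ with $u_0$ and $u_1$ bounded. As $c(\xi)$ takes values in $\g_0$, equation~\eqref{eq:cocycle} gives $\xi w=(i-2)w$. If $\rho_t$ denotes right translation by $\exp t\xi$, then
\[
w=e^{(2-i)t}\rho_tw=e^{(2-i)t}\rho_tu_0+e^{2t}x(\rho_tu_1).
\]
This tends to zero as a distribution when $t\to-\infty$, which proves the claim.

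We say that a cochain $\fn\to\g$ has degree $k$ if it maps $\g_j$ to $\g_{j+k}$. By Kostant's theorem~\cite{Ko}, the complexification of $H^1(\fn,\g)$ is an irreducible $\g_0$-module of highest weight $\theta-\alpha_4$. Here $\theta$ is the highest root of $F_4$, and $\alpha_4$ is the simple root that defines the grading. So $H^1(\fn,\g)$ is concentrated in degree $1$.

By~\eqref{eq:top}, all the components of $c|_\fn$ have degree at most $0$. By~\eqref{eq:cocycle}, the component of highest degree $k$ is an algebraic cocycle with coefficients in $\cB$. It therefore equals $x\mapsto[x,f_k]$ for some $f_k\in\cB\otimes\g_k$. Subtracting $f_k$ from $f$ lowers the highest degree and preserves~\eqref{eq:top}. After finitely many steps, $c|_\fn=0$.

Finally, suppose that $c$ vanishes on $\g_j$ for all $j>i$, where $i\le0$, and let $x\in\g_i$. Then~\eqref{eq:cocycle} gives $y\cdot c(x)=0$ for all $y\in\fn$. If $c(x)\neq0$, its component of highest weight commutes with $\fn$ and thus lies in $\g_2$. This contradicts~\eqref{eq:top}. By descending induction, $c=0$.
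\end{proof}

Theorem~\ref{thm:bounded} involves the whole of $X$, whereas a pinched manifold resembles $X$ only at bounded distances. We therefore need a version of finite range.

\begin{definition}
Let $V$ and $W$ be orthogonal $K$-modules. An \emph{averaging operator} between the associated bundles is an operator of the form
\begin{equation}\label{eq:average}
(B\beta)(u)=\int_\fp b(y)\,\beta(u\exp y)\,dy,
\end{equation}
where $b\colon\fp\to\mathrm{Hom}(V,W)$ is smooth, compactly supported and $K$-equivariant. We put $\|B\|_1=\int|b|\,dy$.
\end{definition}

On $X$, these are the $G$-invariant operators whose kernel is smooth and supported within bounded distance of the diagonal. This class is stable under composition with $d$, $\delta$ and $\TT$ on either side. For each $r>0$ we fix an averaging operator $I_r$ on $\cE^1$ for which $b$ is a non-negative radial scalar function of integral one, supported in $|y|\le r$.

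\begin{proposition}\label{prop:homotopy}
Let $X$ be as in Theorem~\ref{thm:bounded} and let $\eta>0$. There are $r\le\eta$ and averaging operators $B_0\colon\cE^1\to\cE^0$, $B_1\colon\cE^2\to\cE^1$, $E_0$ and $E_1$ such that
\begin{equation}\label{eq:homotopy}
dB_0+B_1d=I_r-E_0-E_1\TT\quad\text{on }\cE^1,\qquad \|E_0\|_1+\|E_1\|_1\le\eta .
\end{equation}
\end{proposition}

\begin{proof}
On the averaging operators of $\cE^1$ we consider the seminorm
\[
N(B)=\inf\{\|E_0\|_1+\|E_1\|_1:\ B=E_0+E_1\TT\}.
\]
Let $\Lambda$ be a linear functional with $|\Lambda|\le N$ that vanishes on all operators $dB_0+B_1d$. By the Hahn-Banach Theorem, it is enough to prove that $|\Lambda(I_r)|\le Cr$, with $C$ depending only on $X$.

Since $N\le\|\cdot\|_1$, there is a bounded $G$-invariant kernel $\Phi(x,y)$ such that
\[
\Lambda(B)=\Tr(B\Phi):=\int_X\tr\bigl(B(o,y)\Phi(y,o)\bigr)\,dy.
\]
We identify kernels with operators. Thus $d\Phi$ is a derivative in the first variable, and $\Phi d$ is one in the second. Any two points are exchanged by a geodesic symmetry, so $\Tr(B\Phi)=\Tr(\Phi B)$.

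The inequality $|\Lambda(E_1\TT)|\le\|E_1\|_1$ gives $|\TT\Phi|\le C$. Hence $\Phi$ is Lipschitz and
\[
|\Lambda(I_r)-\tr\Phi(o,o)|\le Cr .
\]
The identities $\Lambda(B_1d)=0$ and $\Lambda(dB_0)=0$ give $d\Phi=0$ and $\Phi d=0$. By Theorem~\ref{thm:bounded}, applied in the first variable, $\Phi=d\Psi$ for a unique bounded kernel $\Psi$. This kernel is $G$-invariant by uniqueness, and it is of class $C^1$. By~\eqref{eq:d}, its derivative in the first variable is bounded.

Its derivative in the second variable is bounded as well. To see this, write $\Psi(g,h)=\psi(h^{-1}g)$. The function $\psi$ is bounded, is $K$-equivariant on both sides, and has bounded left-invariant derivatives. We must bound its right-invariant derivatives, and it suffices to do so at points $a$ of the closed positive chamber of $A$. In the directions of $\fk$ they are bounded by equivariance. In a direction $z\in\fa\oplus\fn$, the derivative equals the left-invariant derivative along $\Ad(a^{-1})z$, and $|\Ad(a^{-1})z|\le|z|$.

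Consequently, $\Psi d$ is a bounded kernel with $d(\Psi d)=\Phi d=0$. The uniqueness in Theorem~\ref{thm:bounded} gives $\Psi d=0$. On the diagonal, invariance under transvections shows that the covariant derivatives of $\Psi$ in its two variables are opposite. Together with~\eqref{eq:d}, this yields
\[
\tr\Phi(o,o)=\tr(d\Psi)(o,o)=\tr(\Psi d)(o,o)=0. \qedhere
\]
\end{proof}

\section{Main result: global version}\label{s:global}

\begin{theorem}\label{thm:main}
Let $X$ be an irreducible symmetric space of non-compact type. Assume that $X$ has rank at least two and dimension greater than six, or that it is the Cayley hyperbolic plane. For every $\kappa>1$ there is $\varepsilon=\varepsilon(X,\kappa)>0$ such that the following are equivalent for a closed connected manifold $M$:
\begin{enumerate}
\item $M$ is diffeomorphic to $\Gamma\backslash X$ for a torsion-free cocompact lattice $\Gamma\subset G$.
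\item $M$ has a Riemannian metric $g$ that is $\varepsilon$-modelled on $X$.
\end{enumerate}
Moreover, for every $g$ as in (2) there is a metric $g_0$ on $M$, locally isometric to $X$, with $\kappa^{-1}g\le g_0\le\kappa g$.
\end{theorem}

\begin{proof}
Clearly (1) implies (2). A closed manifold locally isometric to $X$ is a quotient of $X$, so it remains to prove the last assertion.

Let $(M_n,g_n)$ be closed and $\varepsilon_n$-modelled on $X$, with $\varepsilon_n\to0$. It suffices to construct, for large $n$, metrics locally isometric to $X$ whose ratio to $g_n$ tends uniformly to $1$. We usually omit the index $n$. Constants $C$ do not depend on $n$, and $o(1)$ refers to $n\to\infty$.

\begin{lemma}\label{lem:cartan}
There are metrics $g_n'$, with $g_n'/g_n\to1$ uniformly, and $K$-structures with connection compatible with $g_n'$, such that $\sup|\TT^j\Omega|\to0$ for every $j\ge0$.
\end{lemma}

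\begin{proof}
We run the flow $\partial_tg=-2\Ric-g$ from $g_n$. It exists with uniformly bounded curvature on a fixed interval $[0,t_0]$, and all the derivatives of the curvature of $g_n'=g(t_0)$ are uniformly bounded~\cite{H,Sh}. The tensor $Z=\Ric+g/2$ satisfies $\partial_tZ=\Delta_LZ-Z$, where $\Delta_L$ is the Lichnerowicz Laplacian. By the maximum principle $|Z|\le C\varepsilon_n$, and so $g_n'/g_n\to1$.

Choose any points $x_n\in M_n$. We pull both metrics back to a ball of fixed small radius in $T_{x_n}M_n$, using the exponential map of $g_n$. On a smaller fixed ball, $g_n$ has harmonic coordinates in which it is bounded in $W^{2,p}$ for all $p<\infty$, and a subsequence converges in $C^1$ (see~\cite[Ch.~11]{Pe}). In these coordinates
\[
g^{ij}\partial_i\partial_jg_{kl}=Q_{kl}(g,\partial g)-2\Ric_{kl},
\]
and the right-hand side converges uniformly. Hence the convergence holds in $W^{2,p}_{\mathrm{loc}}$, and the limit is a smooth Einstein metric. The curvature converges in $L^p_{\mathrm{loc}}$, so the limit has the curvature tensor of $X$ at every point. By the Tricerri-Vanhecke Theorem, it is locally isometric to $X$.

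The pull-backs of $g_n'$ converge uniformly to the same limit. Their curvature bounds make this convergence smooth, after passing to a subsequence and changing coordinates. As the points $x_n$ were arbitrary, $g_n'$ is $o(1)$-modelled on $X$ and $\sup|\nabla^jR|\to0$ for all $j\ge1$.

We now project the curvature of $g_n'$ to the nearest point of the compact orbit $\mathrm{O}(\fp)\cdot R_X$. This gives a smooth tensor field $\hat R$ such that $R-\hat R$ and $\nabla\hat R$ tend to zero with all their derivatives. The frames in which $\hat R$ equals $R_X$ form a $K$-structure $P$. The $\fk$-component of the Levi-Civita form defines a connection $\TT$ on $P$. The tensor $S=\nabla-\TT$ takes values in $\fk^\perp$ and satisfies $S\cdot\hat R=\nabla\hat R$. Thus $S$ tends to zero with all its derivatives, and hence so does $\Omega$.
\end{proof}

We use these structures from now on. H\"older norms, with a fixed exponent $a\in(0,1)$, are computed after pulling back to balls of a fixed radius in the tangent spaces. The interior elliptic estimates are then uniform in $n$. The norms $H^k$ are defined with $\TT$ and integration over $M$. We never compare these two families of norms, which is why neither the diameter nor the injectivity radius appears.

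Let $D=\sum e^i\wedge\TT_{e_i}$. In the expansion of $\Box$ given by~\eqref{eq:d}, the terms $D\partial^*+\partial^*D$ and $D^*\partial+\partial D^*$ are $\pm\sum\ad(e_i)\TT_{e_i}$, up to torsion, and they cancel. This is the identity of Matsushima and Murakami~\cite{MM}. It gives
\[
\Box=DD^*+D^*D+\mathcal A+o(1),
\]
where $o(1)$ is an operator of order at most one. Up to such an operator, $DD^*+D^*D$ is $\TT^*\TT$ plus a bounded term of order zero. By Proposition~\ref{prop:positive} below, $\mathcal A$ is positive definite in degrees $0$ and $2$. Hence, for large $n$,
\begin{equation}\label{eq:gap}
\|\beta\|_{H^1}\le C\bigl(\|d\beta\|_{L^2}+\|\delta\beta\|_{L^2}\bigr),\qquad\beta\in\cE^0\ \text{or}\ \beta\in\cE^2.
\end{equation}
In every degree, integration by parts and the curvature bounds give
\begin{equation}\label{eq:elliptic}
\|\beta\|_{H^{k+2}}\le C_k\bigl(\|\Box\beta\|_{H^k}+\|\beta\|_{L^2}\bigr).
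\end{equation}
Using also the maximum principle and the interior estimates, we fix $\lambda>0$ and $C_*$, independent of $n$, such that for all $\beta\in\cE^1$,
\begin{equation}\label{eq:lambda}
\|\beta\|_{C^1}\le C_*\|(\Box+\lambda)\beta\|_{C^0},\qquad
\|\beta\|_{H^2}\le C_*\|(\Box+\lambda)\beta\|_{L^2}.
\end{equation}

For $u\in P$ and $y\in\fp$, let $u\exp y$ be the image of $u$ under the time-one flow of $\omega^{-1}(y)$. With this convention, formula~\eqref{eq:average} defines each averaging operator on $M$.

\begin{lemma}\label{lem:transfer}
Let $B$ be a fixed averaging operator. For large $n$, it is uniformly bounded on $M$ from $C^0$ to $C^k$ and from $L^2$ to $H^k$, for each $k$. Its norms on $C^0$ and on $L^2$ are at most $(1+o(1))\|B\|_1$. A fixed identity~\eqref{eq:homotopy} holds on $M$ up to an operator whose norms on $C^0$ and on $L^2$ are $o(1)$.
\end{lemma}

\begin{proof}
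Let $J$ be the variation field of the curve $t\mapsto u\exp ty$ produced by a variation $(\dot u,\dot y)$. The structure equation gives
\[
\frac{d}{dt}\omega(J)=\dot y-[y,\omega(J)]+\Omega(y,\omega(J)).
\]
Hence the differential of $(u,y)\mapsto u\exp y$, read through $\omega$, converges to its value in $G$. The convergence is uniform, with all derivatives, for $u\in P$ and bounded $y$. In particular, the diffeomorphism $u\mapsto u\exp y$ has Jacobian $1+o(1)$, because $G$ is unimodular. Minkowski's inequality then gives the bound on $L^2$, and the bound on $C^0$ is clear.

In $G$, the directions $\partial/\partial y$ and the vertical directions span the tangent space at $\exp y$. The same is therefore true at $u\exp y$ for bounded $y$ and large $n$. Vertical derivatives of an equivariant function $\beta$ are algebraic. So every first derivative of $\beta$ at $u\exp y$ is a linear combination of $\beta(u\exp y)$ and its $y$-derivatives, with coefficients that converge smoothly to those in $G$.

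Integrating by parts in $y$, we can thus write $\TT^jB$ and $B\TT$ in the form~\eqref{eq:average}, with kernels $b(u,y)$ of fixed compact support in $y$. These kernels converge uniformly to the corresponding kernels on $X$. The remaining assertions follow from this and~\eqref{eq:d}.
\end{proof}

We apply Proposition~\ref{prop:homotopy} with $\eta=1/(6\lambda C_*)$, and we define on $M$
\[
F_0=\delta+\lambda B_0\colon\cE^1\to\cE^0,\qquad
F_1=\delta+\lambda B_1\colon\cE^2\to\cE^1,
\]
\[
L=dF_0+F_1d\quad\text{on }\cE^1,\qquad L_0=F_0d\quad\text{on }\cE^0 .
\]

\begin{lemma}\label{lem:invertible}
For large $n$, the operators
\[
L\colon C^{2,a}\to C^{0,a},\qquad L\colon H^2\to L^2,\qquad L_0\colon H^3\to H^1
\]
are invertible, with uniformly bounded inverses.
\end{lemma}

\begin{proof}
They are compact perturbations of the self-adjoint elliptic operator $\Box$, so they have index zero. It is enough to bound them from below.

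Integration along the curves $u\exp ty$ gives $\|\beta-I_r\beta\|\le(1+o(1))\,r\|\TT\beta\|$, both in $C^0$ and in $L^2$. By Lemma~\ref{lem:transfer}, the operator
\[
L-(\Box+\lambda)=\lambda(dB_0+B_1d-1)
\]
then has norm at most $3\lambda\eta=1/(2C_*)$, from $C^1$ to $C^0$ and from $H^1$ to $L^2$. Thus~\eqref{eq:lambda} gives $\|\beta\|_{C^1}\le2C_*\|L\beta\|_{C^0}$ and $\|\beta\|_{H^2}\le2C_*\|L\beta\|_{L^2}$. Since $L-\Box$ is uniformly bounded on $C^1$, the Schauder estimates give $\|\beta\|_{C^{2,a}}\le C\|L\beta\|_{C^{0,a}}$.

For $v\in\cE^0$ we have
\begin{equation}\label{eq:commute}
L\,dv=d\,L_0v+F_1[\Omega,v].
\end{equation}
Therefore~\eqref{eq:d} and~\eqref{eq:gap} yield
\[
\|v\|_{H^3}\le C\|dv\|_{H^2}\le C\|L\,dv\|_{L^2}\le C\|L_0v\|_{H^1}+o(1)\|v\|_{H^1}. \qedhere
\]
\end{proof}

For a small $\alpha\in\cE^1$, the form $\omega+\alpha$ is again a Cartan connection. Its curvature is $\Omega_\alpha=\Omega+d\alpha+\frac12[\alpha,\alpha]$, and its covariant derivative is $d_\alpha=d+[\alpha,\cdot\,]$. We consider the equation
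\begin{equation}\label{eq:main}
F_1\Omega_\alpha+d_\alpha F_0\alpha=0,\end{equation}
that is,
\[
L\alpha=-F_1\Omega-\tfrac12F_1[\alpha,\alpha]-[\alpha,F_0\alpha].
\]
The term $F_1\Omega$ is $o(1)$ in $C^{0,a}$. The quadratic terms come from uniformly bounded bilinear maps $C^{2,a}\times C^{2,a}\to C^{0,a}$. By Lemma~\ref{lem:invertible} and the contraction principle, \eqref{eq:main} has a solution with $\|\alpha\|_{C^{2,a}}=o(1)$. It is smooth by elliptic regularity.

\begin{lemma}\label{lem:flat}
For large $n$, this solution satisfies $\Omega_\alpha=0$.
\end{lemma}

\begin{proof}
Suppose that $m=\|\Omega_\alpha\|_{H^1}\neq0$ along a subsequence. Put $\Theta=\Omega_\alpha/m$ and $f=F_0\alpha/m$. The Bianchi identity and~\eqref{eq:main} give
\[
\|\Theta\|_{H^1}=1,\qquad d_\alpha\Theta=0,\qquad F_1\Theta=-d_\alpha f .
\]
Since $\alpha$ is uniformly small, \eqref{eq:gap} implies $\|f\|_{H^1}\le C$. Hence
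\begin{equation}\label{eq:approx}
d\Theta=o(1),\qquad F_1\Theta=-df+o(1)\qquad\text{in }L^2 .
\end{equation}

By~\eqref{eq:gap} and~\eqref{eq:elliptic}, $\Theta=\Box\gamma$ with $\|\gamma\|_{H^3}\le C$. Let $\beta=\delta\gamma$ and $\sigma=\delta d\gamma=\Theta-d\beta$. Both $d\sigma=d\Theta-d^2\beta$ and $\delta\sigma=\delta^2d\gamma$ are $o(1)$ in $L^2$. Using~\eqref{eq:gap} again, we obtain
\begin{equation}\label{eq:exact}
\Theta=d\beta+o(1)\qquad\text{in }H^1 .
\end{equation}

By Lemma~\ref{lem:invertible}, there is $v$ with $L_0v=F_0\beta-f$ and $\|v\|_{H^3}\le C$. From~\eqref{eq:commute}, \eqref{eq:approx} and~\eqref{eq:exact} we get, in $L^2$,
\[
L\beta=dF_0\beta+F_1\Theta+o(1)=d\,L_0v+o(1)=L\,dv+o(1).
\]
Lemma~\ref{lem:invertible} now gives $\beta=dv+o(1)$ in $H^2$. Then~\eqref{eq:exact} shows that $\Theta=[\Omega,v]+o(1)=o(1)$ in $H^1$, a contradiction.
\end{proof}

The flat Cartan connection $\omega+\alpha$ defines a metric $g_0$ locally isometric to $X$. Since $\alpha=o(1)$ uniformly, $g_0/g_n'\to1$, and therefore $g_0/g_n\to1$.
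\end{proof}

\section{Decomposition of the curvature forms}\label{s:decomposition}

It remains to prove that $\mathcal A$ is positive. Vanishing results of this kind are due to Raghunathan~\cite{R} and to Min-Oo and Ruh~\cite{MR2}. We include a proof in the range that we need. The operator $\mathcal A$ preserves the decomposition
\[
\Lambda^2\fp^*\otimes\g=(\Lambda^2\fp^*\otimes\fk)\oplus(\Lambda^2\fp^*\otimes\fp)
\]
into a curvature part and a torsion part, so we can treat them separately.

\begin{proposition}\label{prop:positive}
If $X$ is as in Theorem~\ref{thm:main}, then $\mathcal A$ is positive definite on $\g$ and on $\Lambda^2\fp^*\otimes\g$.
\end{proposition}

\begin{proof}
The operator $\mathcal A$ is non-negative, and its kernel is $\ker\partial\cap\ker\partial^*$. In degree $0$ this is the centralizer of $\fp$, which is trivial.

\smallskip
\noindent\textbf{The curvature part.}
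For $W\in\Lambda^2\fp^*\otimes\fk$, the equation $\partial W=0$ is the first Bianchi identity, and $\partial^*W=0$ says that $W$ is Ricci-flat.

In rank at least two, the identity component of $K$ acts irreducibly on $\fp$ and is not transitive on the unit sphere. Simons' holonomy theorem~\cite{Si} states that, for such a group, every algebraic curvature tensor with values in its Lie algebra is invariant. Thus $W$ is the curvature tensor of a symmetric space, and it vanishes because it is Ricci-flat.

For the Cayley plane, the algebraic curvature tensors with values in $\mathfrak{spin}(9)$ are the multiples of $R_X$~\cite{BG}. Again $W=0$.

\smallskip
\noindent\textbf{The torsion part.}
Let $\{k_s\}$ be an orthonormal basis of $\fk$. On $\Lambda^2\fp^*\otimes\fp$ we have
\[
\mathcal A=\sum_i(\ad e_i)^2+\sum_{i,j}e^i\wedge\iota_{e_j}\ad[e_i,e_j]
=\frac12+\sum_sk_s\otimes k_s .
\]
Take irreducible summands of $\Lambda^2\fp_\C$ and $\fp_\C$, with highest weights $\mu$ and $\nu$ for a maximal torus of $\fk$. On their tensor product, $-2\sum k_s\otimes k_s$ is the Casimir operator of the product minus those of the factors. Its largest eigenvalue is $2\langle\mu,\nu\rangle$. Moreover, $\mu=\nu_1+\nu_2$, where $\nu_1$ and $\nu_2$ are the weights of two independent vectors of $\fp_\C$. We must therefore show that
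\begin{equation}\label{eq:weights}
\langle\nu_1+\nu_2,\nu\rangle<\tfrac12 .
\end{equation}

Suppose that $\g_\C$ is simple, with dual Coxeter number $h^\vee$. Its long roots have squared length $1/h^\vee$ for the Killing form. The algebras with $h^\vee\le3$ are $A_1$, $A_2$ and $B_2$. Their only real forms of rank two are $\mathfrak{sl}(3,\R)$ and $\mathfrak{so}(3,2)$, for which $X$ has dimension five and six. Hence $h^\vee\ge4$.

The non-zero weights of $\fp_\C$ are restrictions of roots, so the left-hand side of~\eqref{eq:weights} is at most $2/h^\vee\le1/2$. Equality would force $\nu_1=\nu_2=\nu$ to have the length of a long root. Only one root restricts to such a weight, so its weight space is a line. This contradicts the choice of $\nu_1$ and $\nu_2$.

If $\g$ is a complex algebra, the non-zero weights of $\fp_\C$ are the roots of $\fk$. The Killing form of $\g$ restricts to twice that of $\fk$, and $\fk$ has dual Coxeter number at least $3$. So these weights have squared length at most $1/6$, and~\eqref{eq:weights} holds.
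\end{proof}

\section{Examples}\label{s:examples}

\subsection*{The horosphere foliation of the real hyperbolic space}

Let $n\ge3$, and let $a_1,\dots,a_{n-1}$ be close to $1$ and not all equal. The cohomogeneity one metrics
\[
dt^2+\sum_ie^{2a_it}dx_i^2
\]
share with $\R\mathrm{H}(n)$ the foliation, the normal flow and the canonical connection of~\cite{CCD}. Their curvature operators have eigenvalues $-a_ia_j$, so they are arbitrarily well modelled on $\R\mathrm{H}(n)$. However, they are not quasi-isometric to it~\cite{P2}. The deformation comes from derivations of $\fn=\R^{n-1}$ that commute with the normal flow and do not belong to $\ad\g_0$. Lemma~\ref{lem:derivation} excludes the analogous deformations in higher rank.

\subsection*{Complete manifolds modelled on the Cayley plane}

Compactness cannot be replaced by completeness in Theorem~\ref{thm:main}. For the Cayley plane, the bracket of $\fn$ is a point of $\Lambda^2(\R^8)^*\otimes\R^7$. This space has dimension $196$, while $\mathrm{GL}(8,\R)\times\mathrm{GL}(7,\R)$ has dimension $113$. So there are arbitrarily close brackets that define non-isomorphic graded algebras $\fn'$. The solvable groups $AN'$, with the same inner product, are arbitrarily well modelled on the Cayley plane. By~\cite{P1}, they are not quasi-isometric to it.

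\subsection*{The remaining models}

Theorem~\ref{thm:main} and~\cite{GT} decide the pinching problem for all irreducible models of non-compact type and dimension at least four, except
\[
\C\mathrm{H}(n),\quad \mathbb H\mathrm{H}(n)\quad(n\ge2),\qquad
\SL(3,\R)/\SO(3),\qquad \SO_0(3,2)/(\SO(3)\times\SO(2)).
\]
We do not settle these cases. For the last two, Theorem~\ref{thm:bounded} and Proposition~\ref{prop:homotopy} hold, and the missing ingredient is the estimate~\eqref{eq:gap} in degree two.

\end{document}
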